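\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,margin=1.15in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Sg}{\mathfrak{S}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\title{Foulkes' conjecture in a subquadratic range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $\Sym^m(\Sym^nV)$ embeds in $\Sym^n(\Sym^mV)$ whenever $n\ge Cm^{3/2}(\log m)^7$, for an absolute constant $C$. The best previous bound was quadratic in $m$. For all $m\le n$ we prove Foulkes' inequality for every partition with at most $n-m+2$ boxes below its second row. We also prove an infinite family of cases of the strengthened Foulkes' conjecture.
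\end{abstract}
\maketitle

\section*{Introduction}

Let $V$ be a complex vector space of sufficiently large dimension and let $\alpha$ be a partition of $mn$. The \emph{plethysm coefficient} $p((n),(m),\alpha)$ counts the summands of $\Sym^n(\Sym^mV)$ isomorphic to the simple $\GL(V)$-module of highest weight $\alpha$. In 1950 Foulkes \cite{Fou} conjectured that
\begin{equation}\tag{1}\label{F}
p((m),(n),\alpha)\le p((n),(m),\alpha)
\end{equation}
whenever $m\le n$. Vessenes \cite{Ves} strengthened this to
\begin{equation}\tag{2}\label{SF}
p((m),(n),\alpha)\le p((a),(b),\alpha)
\end{equation}
whenever $ab=mn$ and $a,b\ge m$.

Bowman and Paget \cite[Theorem A]{BP} used the partition algebra to show that both statements hold, with equality, if the \emph{depth} $\alpha_2+\alpha_3+\cdots$ of $\alpha$ is at most $m$; see also Manivel \cite{Man}. For unrestricted $\alpha$, Brion \cite{Bri} proved \eqref{F} when $n$ is large in terms of $m$. This was recently sharpened by OpenAI \cite{OAI2} to the range $n\ge m(m-1)$. Our first theorem lowers the order of growth.

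\begin{thmA}
There is an absolute constant $C$ such that \eqref{F} holds for every partition $\alpha$ of $mn$ whenever $m\ge2$ and
\[
n\ge C\,m^{3/2}(\log m)^7 .
\]
\end{thmA}

The results of \cite{Bri,OAI2} are obtained by showing that a single homomorphism, the Foulkes--Howe map, is surjective. We instead treat the partitions separately, according to their \emph{second depth}
\[
s(\alpha)=\alpha_3+\alpha_4+\cdots .
\]
When $s(\alpha)=0$, Hermite reciprocity says that \eqref{F} is an equality, so small second depth calls for an exact argument. When $s(\alpha)$ is large there is enough room to argue by counting. Our second theorem, which implies Theorem~A, makes both statements precise.

\begin{thmB}
Let $2\le m\le n$ and let $\alpha$ be a partition of $mn$. Then \eqref{F} holds in each of the following cases:
\begin{enumerate}
\item[(i)] $s(\alpha)\le n-m+2$;
\item[(ii)] $m\ge m_0$, $n\ge m(\log m)^3$ and $s(\alpha)\ge m^{3/2}(\log m)^7$, where $m_0$ is an absolute constant.
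\end{enumerate}
\end{thmB}

Part (i) places no condition on the second row of $\alpha$. We prove it by showing that the Foulkes--Howe map is surjective on the relevant weight spaces. The induction is elementary except at $s(\alpha)=2$. There the obstruction turns out to be the Koszul module that Aprodu, Farkas, Papadima, Raicu and Weyman \cite{AFPRW} used to prove the generic Green conjecture, and we apply their vanishing theorem.

For part (ii) we bound $p((n),(m),\alpha)$ from below by a Kostka number divided by a factorial. As in \cite{BCI,BIP,CIM}, we evaluate symmetrised tableaux at sums of powers of linear forms. The difficulty is to prevent cancellation in the symmetrisation. We do this by choosing a small proportion of the columns at random, so that they determine a colouring of the entries uniquely.

A lemma needed for part (i) also gives the strengthened conjecture, for all partitions, under a divisibility condition.

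\begin{thmC}
Suppose that $ab=mn$, that $m$ divides $a$, and that $a\le b+2$. Then \eqref{SF} holds for every partition $\alpha$ of $mn$.
\end{thmC}

\subsection*{An example}
Take $m=10$ and $n=20$. The quadratic bound does not apply, since it requires $n\ge90$. The theorem of Bowman and Paget covers the partitions of $200$ whose first row has length at least $190$. Theorem~B(i) covers every partition whose first two rows have total length at least $188$, for instance $(94,94,4,4,4)$. Theorem~C shows that $\Sym^{10}(\Sym^{40}V)$ embeds in $\Sym^{20}(\Sym^{20}V)$.

\subsection*{The structure of the paper}
Section~\ref{sec1} reviews the Foulkes--Howe map and earlier work, and proves a cancellation lemma. Section~\ref{sec2} treats partitions of small second depth. Section~\ref{sec3} develops two tools for controlling symmetrised tableaux, which are applied to partitions of large second depth in Section~\ref{sec4}. Theorems A, B and C are deduced in Section~\ref{sec5}.

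\section{Foulkes' conjecture and the Foulkes--Howe map}\label{sec1}

Foulkes' conjecture is known for all $n$ when $m=2$ \cite{Thr}, $m=3$ \cite{DS}, $m=4$ \cite{McK}, $m=5$ \cite{CIM} and $m=6$ \cite{OAI1}. Some families of three-row partitions are treated in \cite{DIP}. The strengthened conjecture holds for $m=2$ \cite{Ves}, and is known for two-row partitions under divisibility conditions \cite{GGS,RSWY}.

Fix $m\ge2$ and let
\[
B=\bigoplus_{n\ge0}B_n,\qquad B_n=\bigl((\Sym^nV)^{\otimes m}\bigr)^{\Sg_m}\cong\Sym^m(\Sym^nV).
\]
For $F_1,\dots,F_m\in\Sym^nV$ write $\langle F_1,\dots,F_m\rangle=\sum_{\sigma\in\Sg_m}F_{\sigma(1)}\otimes\dots\otimes F_{\sigma(m)}$. Componentwise multiplication makes $B$ a graded commutative algebra, with
\begin{equation}\label{mult}
\langle F_1,\dots,F_m\rangle\langle G_1,\dots,G_m\rangle=\sum_{\sigma\in\Sg_m}\langle F_1G_{\sigma(1)},\dots,F_mG_{\sigma(m)}\rangle .
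\end{equation}
Let $A$ be the subalgebra generated by $B_1\cong\Sym^mV$. Then $A_n$ is the image of the \emph{Foulkes--Howe map} $\Sym^n(\Sym^mV)\to B_n$. It is spanned by the elements $\langle F,\dots,F\rangle$ with $F$ \emph{split}, that is, a product of linear forms. The map is not surjective when $m=n=5$ \cite{MN}, but we have the following.

\begin{thm}[{\cite[Theorem 1.1]{OAI2}}]\label{quadratic}
If $m\ge2$ and $n\ge m(m-1)$ then $A_n=B_n$. In particular \eqref{F} holds for all $\alpha$.
\end{thm}

We shall need to cancel a factor from one argument of a multilinear identity. The case $b=1$ of the next lemma is the $\mathfrak{sl}_2$ argument used in Ikenmeyer's proof \cite{Ike} of McKay's propagation theorem. It is applied to one linear factor at a time in \cite{OAI2}. We extend it to arbitrary forms.

\begin{lem}\label{cancel}
Let $G(f;R)$ be a polynomial, homogeneous of degree $d$ in $f\in\Sym^bV$ and linear in $R\in\Sym^{b+r}V$, where $d\le r$. If $G(f;fg)=0$ for all $f\in\Sym^bV$ and $g\in\Sym^rV$, then $G=0$.
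\end{lem}

\begin{proof}
We first show that the hypothesis for split $f$ implies the conclusion for split $f$. Write $f=v_1\cdots v_b$. Suppose, for some $i\ge1$, that $G(f;v_1\cdots v_i\,g)$ vanishes identically in $v_1,\dots,v_b$ and $g\in\Sym^{r+b-i}V$. The polynomial
\[
H=G(f;v_1\cdots v_{i-1}\,x^{r+b-i+1}),\qquad x\in V,
\]
has degree $d$ in $v_i$ and larger degree in $x$. It is killed by the polarisation operator $v_i\cdot\partial_x$. This is the raising operator of a locally finite action of $\mathfrak{sl}_2$ for which $H$ has negative weight, so $H=0$. Since powers span the symmetric power, our supposition holds with $i-1$ in place of $i$. Descending from $i=b$ proves the split case.

Now suppose $G\ne0$ and expand $G(f+cf';R)=\sum_ic^iG_i(f,f';R)$. As $G_d(f,f';R)=G(f';R)$, there is a least $i$ such that $G_i$ does not vanish identically on split $f$. The coefficient of $c^i$ in $G(f+cf';(f+cf')g)=0$ shows that $G_i(f,f';fg)=0$ for split $f$. But $G_i$ has degree $d-i\le r$ in $f$, so this contradicts the split case.
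\end{proof}

\section{Partitions of small second depth}\label{sec2}

Write $V=U\oplus W$, where $U$ is spanned by the first two basis vectors $x_1,x_2$. Let $A_n^s\subseteq B_n^s$ be the parts of $A_n\subseteq B_n$ of total degree $s$ in $W$. Every binary form is split, so $A_n^0=B_n^0$ for all $n$.

\subsection{A Koszul module}
Let $E$ be a finite-dimensional complex vector space and let $K\subseteq\bigwedge^2E$. Write $\mathcal W_q(E,K)$ for the middle homology of the restricted Koszul complex
\[
K\otimes\Sym^qE\longrightarrow E\otimes\Sym^{q+1}E\longrightarrow\Sym^{q+2}E .
\]

\begin{thm}[{\cite[Theorem 1.3]{AFPRW}}]\label{koszul}
Suppose that $\dim E\ge3$ and that no non-zero decomposable element $\varphi\wedge\psi\in\bigwedge^2E^*$ annihilates $K$. Then $\mathcal W_q(E,K)=0$ for all $q\ge\dim E-3$.
\end{thm}

\begin{lem}\label{weighttwo}
If $2\le m\le n$, then $\Sym^{n-2}U\otimes\Sym^{m-1}(\Sym^nU)$ is spanned by the tensors $g\otimes(v^2g)^{\otimes(m-1)}$ with $v\in U$ and $g\in\Sym^{n-2}U$.
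\end{lem}

\begin{proof}
Regard $U$ as $H^0(\PP^1,\mathcal O(1))$ and let $\pi:(\PP^1)^m\to\PP^m$ be the quotient by $\Sg_m$. Then $\pi^*\mathcal O(1)=\mathcal O(1,\dots,1)$ and $H^0(\PP^m,\mathcal O(n))=B_n^0=\Sym^nE$, where $E=\Sym^mU$. Since $\Omega^1_{\PP^1}\cong\mathcal O(-2)$, the space in the statement is the space of invariant sections of $\Omega^1_{(\PP^1)^m}\otimes\pi^*\mathcal O(n)$.

Every $\Sg_m$-invariant polynomial one-form on $\CC^m$ is a combination, with symmetric coefficients, of the differentials of the elementary symmetric polynomials \cite{Sol}. Apply this on the charts $(\PP^1\setminus\{\text{point}\})^m$, which cover $(\PP^1)^m$. Together with the Euler sequence, it identifies our space with
\[
H^0(\PP^m,\Omega^1(n))=\ker\bigl(E\otimes\Sym^{n-1}E\to\Sym^nE\bigr).
\]

Let $v,u$ be a basis of $U$ and let $z_i$ be the coordinate $u/v$ on the $i$th factor. Put $e_0=v^{\otimes m}$ and $e_1=e_0\sum_iz_i$, both of which lie in $E$. Up to non-zero scalars, $1\otimes(v^2)^{\otimes(m-1)}$ corresponds to
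\[
e_0^2\sum_idz_i=e_0\,de_1-e_1\,de_0,
\]
that is, to $v^m\wedge v^{m-1}u\in\bigwedge^2E$. Let $K$ be the span of these elements. The tensor $g\otimes(v^2g)^{\otimes(m-1)}$ is obtained on multiplying by $g^{\otimes m}$, and the elements $g^{\otimes m}$ span $\Sym^{n-2}E$. The quotient by the span of our tensors is therefore $\mathcal W_{n-2}(E,K)$.

View $\varphi,\psi\in E^*$ as the forms $v\mapsto\varphi(v^m)$ and $v\mapsto\psi(v^m)$. If $\varphi\wedge\psi$ annihilates $K$, then $\varphi\,\partial_u\psi=\psi\,\partial_u\varphi$ for every $u$, so $\varphi$ and $\psi$ are proportional. As $n-2\ge m-2=\dim E-3$, Theorem~\ref{koszul} applies.
\end{proof}

\subsection{Surjectivity in small degree}

\begin{thm}\label{small}
If $m\ge2$, $s\ge0$ and $n\ge m+s-2$, then $A_n^s=B_n^s$.
\end{thm}

\begin{proof}
We use induction on $s$, and may assume $s\ge1$. The space $B_n^s$ is spanned by the elements
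\begin{equation}\label{span}
\langle\omega_1R_1,\dots,\omega_\ell R_\ell,F,\dots,F\rangle ,
\end{equation}
where $\omega_i\in\Sym^{a_i}W$, $R_i\in\Sym^{n-a_i}U$, the $a_i$ are positive with sum $s$, and $F=v_1\cdots v_n\in\Sym^nU$ is squarefree. We show that these lie in $A_n$ by a second induction on $\ell$. When $\ell=1$ we may assume that $\omega_1=w^s$ with $w\in W$.

\smallskip
\emph{The case $\ell=1$, $s=2$.} For $v\in U$, $g\in\Sym^{n-2}U$ and $c\in\CC$, the form $P=(v^2+cw^2)g$ is split. The coefficient of $c$ in $\langle P,\dots,P\rangle$ shows that $\langle w^2g,v^2g,\dots,v^2g\rangle\in A_n$. Now apply Lemma~\ref{weighttwo}.

\smallskip
\emph{The case $\ell=1$, $s\ne2$.} Put
\[
Y=\langle w^sR,F,\dots,F\rangle,\qquad Y'=(m-1)\sum_{i=1}^n\langle w^{s-1}v_iR,\;wF/v_i,\;F,\dots,F\rangle .
\]
The operators $w\,\partial/\partial x_1$ and $w\,\partial/\partial x_2$ belong to $\mathfrak{gl}(V)$, so they preserve $A_n$. Euler's formula and the identity $\sum_jx_j\otimes\partial F/\partial x_j=\sum_iv_i\otimes F/v_i$ give
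\[
\sum_{j=1}^2w\frac{\partial}{\partial x_j}\langle w^{s-1}x_jR,F,\dots,F\rangle=(n-s+2)Y+Y' .
\]
On the other hand, \eqref{mult} gives
\[
\frac1{(m-1)!}\sum_{i=1}^n\langle w,v_i,\dots,v_i\rangle\langle w^{s-1}R,F/v_i,\dots,F/v_i\rangle=nY+Y' .
\]
By induction $B_n^{s-1}$ and $B_{n-1}^{s-1}$ are contained in $A$, so both left-hand sides lie in $A_n$. Subtracting, we find that $(2-s)Y\in A_n$.

\smallskip
\emph{The case $\ell\ge2$.} Put $a=a_\ell$, so that $0<a<s$. We claim that
\begin{equation}\label{claim}
B_a^a\,B_{n-a}^{s-a}\subseteq A_n .
\end{equation}
By induction, $B_{n-a}^{s-a}$ is spanned by products of $n-a$ elements of $B_1$, each homogeneous in $W$. At most $s-a$ factors of such a product have positive degree in $W$. Hence $B_{n-a}^{s-a}=B^0_{n-s}A^{s-a}_{s-a}$. Moreover $B_a^aB_{n-s}^0\subseteq B^a_{n-s+a}$, and this lies in $A$ by induction because $n-s+a\ge m+a-2$. The claim follows.

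Let $T$ be a linear functional on $B_n^s$ which vanishes on $A_n^s$. Take $f\in\Sym^aU$, $g\in\Sym^{n-a}U$ and $g_i\in\Sym^{n-a-a_i}U$. By \eqref{claim}, $T$ vanishes on
\[
\langle\omega_\ell,f,\dots,f\rangle\langle\omega_1g_1,\dots,\omega_{\ell-1}g_{\ell-1},g,\dots,g\rangle .
\]
Expand this using \eqref{mult}. The terms in which $\omega_\ell$ multiplies another $\omega_i$ lie in $A_n$, by the induction on $\ell$. The remaining terms are all equal, so
\[
T\langle\omega_1fg_1,\dots,\omega_{\ell-1}fg_{\ell-1},\,\omega_\ell g,\,fg,\dots,fg\rangle=0 .
\]
For each $i<\ell$, the form $f$ occurs in at most $m-2$ arguments other than the $i$th, while $\deg g_i\ge n-s\ge m-2$. We may therefore apply Lemma~\ref{cancel}, with $U$ in place of $V$, to the first $\ell-1$ arguments in turn. This gives
\[
T\langle\omega_1R_1,\dots,\omega_{\ell-1}R_{\ell-1},\,\omega_\ell g,\,F,\dots,F\rangle=0
\]
for all $R_1,\dots,R_{\ell-1}$, whenever $g$ divides $F$. The divisors $v_1\cdots v_{n-a+1}/v_i$ of $F$, for $1\le i\le n-a+1$, form a basis of $\Sym^{n-a}U$. So $T$ vanishes on \eqref{span}, which therefore lies in $A_n$.
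\end{proof}

\section{Symmetrised tableaux}\label{sec3}

Throughout this section and the next, $L=\log m$ is the natural logarithm and $m$ exceeds a suitable absolute constant. All implied constants are absolute, and $o(\cdot)$ refers to $m\to\infty$, uniformly in the other parameters. We write $[N]=\{1,\dots,N\}$.

\subsection{Definitions}
Take $\dim V=m$. Attach a vector variable $y_v\in V^*=\CC^m$ to each \emph{position} $v\in[N]$. If $S$ is an ordered set of $l\le m$ positions, the \emph{bracket} $\Delta(S)$ is the determinant formed from the first $l$ coordinates of the $y_v$ with $v\in S$.

A \emph{tableau polynomial} of shape $\beta$ is a product of brackets whose sizes are the column lengths of $\beta$. Its \emph{content} records the degree in each $y_v$. The tableau polynomials of shape $\beta$ and content $d$ span the space of highest weight vectors of weight $\beta$ in $\bigotimes_v\Sym^{d_v}V$. The dimension of this space is the Kostka number $K_{\beta,d}$; see \cite[Chapter 8]{Ful}. The group $\Sg_N$ acts by permuting positions. If $M$ has shape $\beta$ and content $(m^N)$, then $\sum_{\sigma\in\Sg_N}\sigma M$ lies in the space of highest weight vectors of weight $\beta$ in $\Sym^N(\Sym^mV)$.

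For the rest of this section fix integers $N,h,j,t$ such that
\begin{equation}\label{standing}
mL^3\le N<m^2,\qquad h=3j\le m,\qquad j\text{ is a power of }2,\qquad j\mid t,\qquad m\le t\le N/10 .
\end{equation}
Put $r=8h$, $k=2r-1$ and $q=\lfloor(N-t-5)/k\rfloor$. Then $q\to\infty$ and
\[
\frac{N}{20h}\le q\le\frac N{15h}.
\]
Divide $[N]$ into a set $F$ of $t$ \emph{free} positions and \emph{colour classes} $C_1,\dots,C_k$. We arrange that $|C_1|=q+2$, that $|C_k|\in\{q+3,q+4\}$, and that every other class has size $q$ or $q+1$.

\begin{defn}
Take a vector space with basis $\epsilon_1,\dots,\epsilon_r$ and $\eta_v$ for $v\in F$. Define
\[
u_v=\begin{cases}\epsilon_i&\text{if }v\in C_{2i-1},\\ \epsilon_i+\epsilon_{i+1}&\text{if }v\in C_{2i},\\ \eta_v&\text{if }v\in F.\end{cases}
\]
A set $S$ of positions is \emph{independent} if the family $(u_v)_{v\in S}$ is linearly independent. The \emph{units} are the sets $C_{2i-1}\cup C_{2i}$ for $i<r$, the set $C_k$, and the singletons in $F$.
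\end{defn}

By triangularity, a set meeting each unit at most once is independent.

Fix a generic linear map $\gamma$ from the span of the $\epsilon_i$ to $\CC^m$. The \emph{specialisation} of a polynomial is obtained by putting $y_v=\gamma(u_v)$ for $v\notin F$, leaving the $y_v$ with $v\in F$ as variables. Thus $\Delta(S)$ has non-zero specialisation if and only if $S$ is independent.

\subsection{Columns which determine the colouring}
The next proof is a first moment argument, of the kind used to show that a colouring planted in a random graph is unique.

\begin{prop}\label{rigid}
Let $\Lambda=\lceil qL^2\rceil$. There are independent sets $S_1,\dots,S_\Lambda$, of any prescribed sizes in $[h,2h)$, such that:
\begin{enumerate}
\item[(i)] no position lies in more than $L^3$ of the sets;
\item[(ii)] if $\sigma\in\Sg_N$ and every $\sigma(S_i)$ is independent, then $\sigma(C_c)=C_c$ for every colour $c$.
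\end{enumerate}
\end{prop}

\begin{proof}
We choose the sets independently at random, as follows. To form a set $S$, sample $h$ positions uniformly and independently. Keep an entry of the sample if its vector is not in the span of the vectors of the other $h-1$ entries. The entries kept form an independent set. Enlarge it to the prescribed size by repeatedly adding a position, chosen uniformly from those whose vector is outside the current span.

Each of the families $(\epsilon_i)$, $(\epsilon_i+\epsilon_{i+1})$ and $(\eta_v)$ is linearly independent. A subspace of dimension less than $2h$ therefore contains the vectors of at most $4h(q+4)+2h\le N/2$ positions. So the procedure is well defined, and a given position lies in $S$ with probability at most $5h/N\le1/(3q)$. The number of sets containing that position is a sum of independent indicator variables, with total mean at most $L^2$. It exceeds $L^3$ with probability at most $(e/L)^{L^3}=o(1/N)$. Hence (i) holds with probability $1-o(1)$.

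Let $Q$ be an independent set of size $2$ or $3$. Call $v$ \emph{near} $Q$ if some basis vector occurs both in $u_v$ and in the vector of a member of $Q$. At most $15(q+4)$ positions are near $Q$. For a set $P$ of at most $q$ positions, let $\mathcal E(Q,P)$ be the following event: each member of $Q$ occurs exactly once in the sample, and no other entry of the sample lies in $P$ or is near $Q$. On this event $Q\subseteq S$. The other entries have to avoid at most $16(q+4)\le2N/h$ positions, so
\begin{equation}\label{event}
\Pr\mathcal E(Q,P)\ge\frac{h!}{(h-|Q|)!}\,N^{-|Q|}\Bigl(1-\frac2h\Bigr)^h\ge\delta q^{-|Q|}
\end{equation}
for an absolute constant $\delta>0$. We claim that, with probability $1-o(1)$:
\begin{enumerate}
\item[(a)] every set $P$ of $q$ positions which is not contained in a colour class has two members in some $S_i$;
\item[(b)] for any three colours whose vectors are linearly independent, some $S_i$ meets all three classes.
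\end{enumerate}

For (a), let $x=q-\max_c|P\cap C_c|\ge1$. Each member of $P$ forms an independent pair with at least $\min(x,q-1)\ge x/2$ others. So $P$ contains at least $qx/4$ independent pairs $Q$. The corresponding events $\mathcal E(Q,P)$ are disjoint. By \eqref{event}, each $S_i$ contains two members of $P$ with probability at least $\delta x/(4q)$. A set $P$ is determined by a maximising colour $c$ together with $C_c\setminus P$ and $P\setminus C_c$. There are thus at most $kN^{x+4}N^x\le N^{7x}$ sets with a given value of $x$. Since $N<m^2$, the probability that (a) fails is at most
\[
\sum_{x\ge1}N^{7x}e^{-\delta xL^2/4}=o(1).
\]
For (b), let $Q$ run over the transversals of the three classes. There are at least $q^3$ of them, and the events $\mathcal E(Q,\emptyset)$ are disjoint. So (b) fails with probability at most $k^3e^{-\delta\Lambda}=o(1)$.

Fix sets satisfying (i), (a) and (b), and let $\sigma$ be as in (ii). No $S_i$ contains two members of $\sigma^{-1}(C_c)$. By (a), every $q$-subset of $\sigma^{-1}(C_c)$ lies in a colour class. Hence $\sigma^{-1}(C_c)\subseteq C_{\pi(c)}$ for some colour $\pi(c)$. As $2q>q+4$, the map $\pi$ is a permutation. Comparing total sizes, we see that all the inclusions are equalities. In particular $\pi$ preserves the sizes of the classes, so it fixes $1$ and $k$.

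By (b), $\pi$ permutes the dependent triples of colours. These are the triples $\{2i-1,2i,2i+1\}$ for $1\le i<r$. They form a path, in which consecutive triples share one odd colour, and only the first contains $1$. So $\pi$ fixes each triple, hence each odd colour, and hence each even colour.
\end{proof}

\subsection{Separating the free positions}
A \emph{mark} is a polynomial $\omega(y_{v_1},\dots,y_{v_j})$, where $v_1,\dots,v_j$ are distinct free positions and $\omega$ is an alternating $j$-linear form in the first $h$ coordinates.

\begin{prop}\label{marks}
There are an integer $w=O(\sqrt t)$ and polynomials $\mu_\tau$, for $\tau\in\Sg_F$, such that $\det(\sigma\mu_\tau)_{\sigma,\tau\in\Sg_F}\ne0$. Each $\mu_\tau$ is a product of $wt/j$ marks and has degree $w$ in every free position.
\end{prop}

\begin{proof}
Put $g=t/j\ge3$ and $b=\lceil\sqrt g\rceil$. Identify $F$ with $[j]\times\ZZ/g$, and $\CC^h$ with $(\CC^3)^{\oplus j}$. Choose distinct points $P_x$, for $x\in\ZZ/g$, from the grid $\{1\}\times[b]\times[b]\subseteq\CC^3$. For each $x$ there is a product of $2(b-1)$ linear forms which is non-zero at $P_x$ and vanishes on the rest of the grid. Let $y^0$ be the configuration in which $y^0_{(i,x)}$ is the point $P_x$ in the $i$th summand.

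Let $\varphi_i$ be a linear form on the $i$th summand and let $G$ be a $j$-subset of $F$. If $G$ is the graph of a function $f:[j]\to\ZZ/g$, then $\varphi_1\wedge\dots\wedge\varphi_j$ takes the value $\pm\prod_i\varphi_i(P_{f(i)})$ on $(y^0_v)_{v\in G}$. Otherwise it takes the value $0$. So for each graph $G$ there is a product $\mu^G$ of $2(b-1)$ marks on the positions of $G$ such that $(\sigma\mu^G)(y^0)\ne0$ if and only if $\sigma(G)=G$.

Let $D=\log_2j$. Put $f_0=0$, and let $f_1(i),\dots,f_D(i)\in\{0,1\}$ be the binary digits of $i-1$. Let $\mu$ be the product of the $\mu^G$ over the graphs of the functions $f_l+x$, for $0\le l\le D$ and $x\in\ZZ/g$. Each free position lies in one graph for each $l$, and these $D+1$ graphs have no other common member. Hence $(\sigma\mu)(y^0)\ne0$ if and only if $\sigma=1$. The degree of $\mu$ in each free position is
\[
w=2(b-1)(D+1)\le2\sqrt{t/j}\,(1+\log_2j)=O(\sqrt t).
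\]
Put $\mu_\tau=\tau\mu$. At $y^0$, the matrix $(\sigma\mu_\tau)$ has exactly one non-zero entry in each row and column.
\end{proof}

\section{Partitions of large second depth}\label{sec4}

In this section we prove the following.

\begin{thm}\label{large}
Let $m$ be sufficiently large and let $mL^3\le n<m^2$. If $\alpha$ is a partition of $mn$ with $s(\alpha)\ge m^{3/2}L^7$, then \eqref{F} holds.
\end{thm}

We may assume that $\alpha$ has at most $m$ rows, since otherwise the left-hand side of \eqref{F} is zero. Write $s=s(\alpha)$. We regard partitions as multisets of columns, so that the sum of two partitions is the union of their columns. Let $D_x(\nu)$ denote the dimension of the simple $\GL_x(\CC)$-module of highest weight $\nu$.

\subsection{Dividing up the columns}\label{divide}
We have $p((1),(m),(m))=1$. We also have $p((4),(m),(2m,2m))>0$, by Hermite reciprocity and the existence of invariants of degrees $2$ and $3$ of the binary quartic. Repeatedly delete from $\alpha$ either $m$ columns of length $1$ or $2m$ columns of length $2$, for as long as this can be done leaving at least $m^2L^3$ boxes. Call the resulting partition $\beta$, and write $|\beta|=mN$. Multiplication by a non-zero highest weight vector is injective in the domain $\Sym(\Sym^mV)$, so
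\begin{equation}\label{semigroup}
p((n),(m),\alpha)\ge p((N),(m),\beta).
\end{equation}
The columns of length at least $3$ contain between $s$ and $3s$ boxes. When the deletions stop, either $N<mL^3+4$ or $mN\le3s+5m$. Hence
\[
mL^3\le N\le mL^3+3s/m+5,\qquad N<m^2 .
\]
Put
\[
t_0=mL^2+N^{2/3},\qquad X=t_0^{3/2}+NL^2 .
\]
Then $t_0=o(N)$, $t_0=O(m^{4/3})$ and $X=O(m^{3/2}L^3+NL^2)$. The bounds on $N$ and $s$ give
\begin{equation}\label{Xsmall}
XL^3=o(s),\qquad XL^3=o(mt_0).
\end{equation}

Group the columns of $\beta$ of length at least $3$ according to which interval $[h,2h)$ contains their length, where $h=3,6,12,\dots$. There are at most $2L$ non-empty groups. By \eqref{Xsmall}, some group contains at least $XL^2$ boxes. Choose the largest such $h$, and call its group $\mathcal H$. The columns of length at least $2h$ then contain at most $2XL^3$ boxes.

Put $j=h/3$ and choose a multiple $t$ of $j$ with $t_0\le t\le2t_0$. The conditions \eqref{standing} hold, so Section~\ref{sec3} applies. We divide the columns of $\beta$ into three parts.
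\begin{itemize}
\item The \emph{reserved} columns are the $\Lambda+2wt/j$ shortest members of $\mathcal H$. This number is $O(X/h)$, so $\mathcal H$ has enough members, and the reserved columns contain $O(X)$ boxes.
\item List the other columns of $\beta$ by decreasing length. The partition $\nu$ is the longest initial segment of this list with at most $mt/2$ boxes. Thus $|\nu|>mt/2-m$. By \eqref{Xsmall}, $\nu$ includes every column of length at least $2h$.
\item The remaining columns form a partition $\phi$. It has fewer than $2h$ rows and at least $mN/2$ boxes.
\end{itemize}

\subsection{A lower bound}

\begin{prop}\label{lower}
We have $p((N),(m),\beta)\ge D_t(\nu)/(2mt)^t$.
\end{prop}

\begin{proof}
Let $d$ be a composition of $|\nu|$, indexed by $F$, whose parts differ by at most one. Since $d$ is least in the dominance order, $K_{\nu,d}$ is the largest weight multiplicity of the $\GL_t(\CC)$-module of highest weight $\nu$. The number of weights is at most $\binom{|\nu|+t}{t}\le(2m)^t$. It is therefore enough to show that
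\begin{equation}\label{kostka}
t!\;p((N),(m),\beta)\ge K_{\nu,d}.
\end{equation}
We fill the columns of $\beta$ in four steps.

\smallskip
\emph{Step 1.} Fill $\Lambda$ of the reserved columns with sets $S_i$ from Proposition~\ref{rigid}.

\smallskip
\emph{Step 2.} Arrange the other reserved columns in $wt/j$ pairs. For a pair with lengths $l$ and $l'$, choose positions $p_i\in C_{2i-1}$ for $1\le i\le l+l'-j$. This is possible because $l+l'<r$. We make these choices once and for all, running cyclically through each class as the pair varies. Each position is then chosen at most $1+wt/(jq)=O(\sqrt t)$ times.

Given $j$-subsets $G\subseteq F$ and $J\subseteq[l]$, the pair can be filled to give
\[
\Delta\bigl(G\cup\{p_i:i\in[l]\setminus J\}\bigr)\;\Delta\bigl(\{p_i:i\in J\}\cup\{p_{l+1},\dots,p_{l+l'-j}\}\bigr).
\]
The content of this product does not depend on $J$, and the second bracket specialises to a non-zero constant. The first $l$ coordinates of $\gamma(\epsilon_1),\dots,\gamma(\epsilon_l)$ give a basis of $\CC^l$. As $J$ varies, the first bracket therefore specialises to a basis of the alternating $j$-linear forms on $\CC^l$, evaluated at $(y_v)_{v\in G}$. Since $l\ge h$, every mark on $G$ is the specialisation of a linear combination of these products.

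Using one pair for each mark, we obtain each $\mu_\tau$ of Proposition~\ref{marks} as the specialisation of a linear combination of fillings. The content of these fillings is independent of $\tau$.

\smallskip
\emph{Step 3.} On the columns of $\nu$, use any linear combination $T$ of tableau polynomials of shape $\nu$ and content $d$ in the free positions. Such $T$ form a space of dimension $K_{\nu,d}$.

\smallskip
\emph{Step 4.} So far each position has been used at most $L^3+O(\sqrt t)+\lceil m/2\rceil\le m$ times. Call the shortfall from $m$ its \emph{deficit}. The deficits do not depend on $\tau$ or $T$, and they sum to $|\phi|$. The total deficit of a unit is at most
\[
2(q+4)m\le\frac{mN}{4h}\le\frac{|\phi|}{2h}.
\]
As $\phi$ has fewer than $2h$ rows, $\phi_1+\dots+\phi_i\ge i|\phi|/(2h)$ for $i\le2h$. So $\phi$ dominates the partition formed by the deficits of the units, and there is a semistandard tableau of shape $\phi$ with that content. Replace the occurrences of each unit by its positions, using each position as often as its deficit. Every column now meets each unit at most once, and so is independent. Fix this filling of $\phi$.

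\smallskip
For each $\tau$ and $T$ we have constructed a linear combination $M$ of tableau polynomials of shape $\beta$ and content $(m^N)$. It is divisible by $\prod_i\Delta(S_i)$. It specialises to $\Theta\mu_\tau T$, where $\Theta$ is a fixed non-zero polynomial coming from Steps 1 and 4. By Proposition~\ref{rigid}(ii), $\sigma M$ specialises to zero unless $\sigma$ preserves every colour class. Hence $\sum_{\sigma\in\Sg_N}\sigma M$ specialises to $\prod_c|C_c|!$ times
\[
\Phi_\tau(T)=\sum_{\sigma\in\Sg_F}\sigma(\mu_\tau)\,\sigma(\Theta T).
\]
The linear map $\Phi_\tau$ therefore has rank at most $p((N),(m),\beta)$. If $\Phi_\tau(T)=0$ for all $t!$ choices of $\tau$, then $\Theta T=0$ by Proposition~\ref{marks}, and so $T=0$. This proves \eqref{kostka}.
\end{proof}

\subsection{Comparing dimensions}

\begin{proof}[Proof of Theorem~\ref{large}]
Write $\alpha=\nu+\kappa$. The module $\Sym^m(\Sym^nV)$ is contained in $(\Sym^nV)^{\otimes m}$, and the simple module of highest weight $\nu+\kappa$ is contained in the tensor product of those of highest weights $\nu$ and $\kappa$. Thus
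\[
p((m),(n),\alpha)\le K_{\alpha,(n^m)}\le D_m(\alpha)\le D_m(\nu)D_m(\kappa).
\]
By the hook-content formula,
\[
\rho:=\frac{D_t(\nu)}{D_m(\nu)}=\prod_{i\ge1}\prod_{c=1}^{\nu_i}\frac{t+c-i}{m+c-i},
\]
and every factor is at least $1$. In view of \eqref{semigroup} and Proposition~\ref{lower}, it suffices to prove that
\begin{equation}\label{goal}
\rho\ge(2mt)^tD_m(\kappa).
\end{equation}

The partition $\nu$ has at least $t/2-1$ columns. Call its first $\lceil t/4\rceil$ columns \emph{leading}. Let $Z$ be the number of boxes they contain and let $\ell$ be the length of the last of them, so that $Z\ge t\ell/4$. We claim that
\begin{equation}\label{loss}
\log D_m(\kappa)=O(Z/L).
\end{equation}
Write $\kappa=\kappa'+\kappa''$, where $\kappa'$ consists of the reserved columns longer than $\ell$. The columns of $\phi$ have length at most $\ell$, and the deleted columns have length at most $2$. So $\kappa''$ has at most $2\ell$ rows, each shorter than $m^3$. Since $t\ge mL^2$,
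\[
\log D_m(\kappa'')\le\sum_i\log\binom{\kappa''_i+m-1}{m-1}\le6m\ell L\le24Z/L .
\]
Suppose that $\kappa'$ is non-empty. The reserved columns are the shortest in $\mathcal H$, so every unreserved member of $\mathcal H$ is longer than $\ell$, and is therefore a leading column. Hence $Z\ge XL^2/2$ and $\log D_m(\kappa')\le|\kappa'|L=O(XL)=O(Z/L)$. This proves \eqref{loss}.

\smallskip
\emph{Suppose first that $Z\ge10tL$.} Each box in a leading column contributes a factor of at least $2$ to $\rho$, because $t\ge2m+t/4$. So $\rho\ge2^Z$. As $2mt\le m^3$, we have $(2mt)^t\le e^{3tL}\le e^{0.3Z}$. Now \eqref{goal} follows from \eqref{loss}.

\smallskip
\emph{Suppose instead that $Z<10tL$.} Then $\log D_m(\kappa)=O(t)$, and every non-leading column of $\nu$ has length at most $\ell\le40L$. The number of boxes of $\nu$ in columns of length at least $3$ is at least
\[
\min\bigl(|\nu|,\,XL^2-O(X)\bigr)\ge XL^2/2\ge t^{3/2}L^2/6 .
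\]
The $Z$ boxes in leading columns are negligible in comparison. Counting the non-leading columns, we obtain an absolute constant $\delta>0$ with
\[
\nu_1\ge\delta mt/L,\qquad\nu_2\ge\nu_3\ge\delta t^{3/2}L .
\]
The contribution of row $i$ to $\rho$ is
\[
\prod_{x=m-i+1}^{t-i}\frac{\nu_i+x}{x}\ge(\nu_i/t)^{t-m}.
\]
Using the first three rows, and the estimate $m\log(mtL)=O(t)$, we find that
\[
\rho\ge(\delta^3mtL)^{t-m}\ge(2mt)^tL^te^{-O(t)} .
\]
Since $D_m(\kappa)=e^{O(t)}$ and $L\to\infty$, this gives \eqref{goal}.
\end{proof}

\section{Consequences for the conjectures of Foulkes and Vessenes}\label{sec5}

\begin{proof}[Proof of Theorem B]
The $\alpha$-weight space of $B_n$ lies in $B_n^{s(\alpha)}$. In case (i), Theorem~\ref{small} shows that it lies in $A_n$. So the simple module of highest weight $\alpha$ has the same multiplicity in $A_n$ as in $B_n$. As $A_n$ is a quotient of $\Sym^n(\Sym^mV)$, we obtain \eqref{F}. Case (ii) follows from Theorem~\ref{large} if $n<m^2$, and from Theorem~\ref{quadratic} otherwise.
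\end{proof}

\begin{proof}[Proof of Theorem A]
We may assume that $m_0\ge3$. Suppose that $m\ge m_0$ and $n\ge m+m^{3/2}(\log m)^7$. Then $n\ge m(\log m)^3$, and every partition of $mn$ satisfies (i) or (ii) of Theorem~B. So $C=2$ suffices for these $m$. Theorem~\ref{quadratic} covers the finitely many remaining values of $m$, after enlarging $C$.
\end{proof}

The homomorphism in the final proof is induced by raising a form to a power. For binary forms it was studied by Abdesselam and Chipalkatti, and shown to have maximal rank by Raicu, Sam, Weyman and Yang; see \cite{RSWY} and the references there. Our argument applies in every dimension, in a smaller range of degrees.

\begin{proof}[Proof of Theorem C]
Write $a=km$, so that $n=kb$. The polynomial map $f\mapsto(f^k)^{\otimes m}$ is homogeneous of degree $a$ on $\Sym^bV$. It therefore induces a homomorphism $\Sym^a(\Sym^bV)\to\Sym^m(\Sym^nV)$. We show that this is surjective. Equivalently, we show that a symmetric $m$-linear form $T$ on $\Sym^{kb}V$ is zero if $T(f^k,\dots,f^k)=0$ for all $f\in\Sym^bV$.

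Fix $k$ and $b$, and use induction on $m$ subject to $km\le b+2$; the case $m=0$ is trivial. Differentiating in $f$ gives
\[
T(f^{k-1}g,f^k,\dots,f^k)=0\qquad\text{for all }f,g\in\Sym^bV .
\]
For $i=k-2,k-3,\dots,0$ in turn, apply Lemma~\ref{cancel} to $G(f;R)=T(f^iR,f^k,\dots,f^k)$. The degree of $G$ in $f$ is at most $km-2\le b$, and $r=(k-i-1)b\ge b$, so the lemma applies. We conclude that $T(R,f^k,\dots,f^k)=0$ for all $R\in\Sym^{kb}V$. By induction, $T(R,-,\dots,-)=0$ for every $R$.
\end{proof}

\begin{rmk}
Foulkes' conjecture itself remains open. By Theorem~B, a counterexample with $m\ge m_0$ and $n\ge m(\log m)^3$ would have to satisfy
\[
n-m+2<s(\alpha)<m^{3/2}(\log m)^7 .
\]
We have not computed $m_0$ or $C$, nor optimised the powers of $\log m$. The proof of Theorem~B(ii) compares multiplicities, so it does not show that the Foulkes--Howe map is surjective in the range of Theorem~A.
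\end{rmk}

\end{document}
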